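\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{que}[thm]{Question}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
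\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Irredundant generation of $p$-adic simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In 2009 Glasner \cite{Gl09} proved that if $G$ is $\PSL_2$ of a non-archimedean local field and $k\ge 3$, then $\Aut(F_k)$ acts ergodically on the set of representations $F_k\to G$ with dense image. The reason is that almost every such representation is \emph{redundant}: some proper free factor of $F_k$ already has dense image. For $\PSL_2(\C)$, Minsky \cite{Mi13} found the opposite behaviour, namely an open set of dense representations none of which is redundant. This contrast between the two kinds of local fields is known as the Yair dichotomy; see the surveys \cite{Lu11,Ge24}.

The archimedean side is now known to extend to higher rank. Using the primitive stable representations of \cite{Mi13,KK21}, Cohen and Vigdorovich \cite{CV26} proved that every non-amenable connected Lie group receives non-redundant dense representations of free groups of arbitrarily large rank, and they asked to what extent their results have $p$-adic analogues. On the $p$-adic side, Glasner's argument depends on the action on a tree, and the recent work \cite{GL26} concerns $\PSL_2(\Q_p)$. As far as we know, it has not been decided for a single $p$-adic group of higher rank, $\SL_3(\Q_p)$ included, whether almost every dense representation is redundant, or whether the action is ergodic.

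We settle both questions for all non-compact simple $p$-adic groups. The answer depends only on the rank, and in higher rank it is Minsky's picture that holds.

Throughout, $K$ is a finite extension of $\Q_p$, $\G$ is a connected, simply connected, absolutely almost simple $K$-group with $\rank_K\G\ge 1$, and $G=\G(K)$. The space $\Hom(F_k,G)=G^k$ carries the product topology and the Haar measure, and $\Aut(F_k)$ preserves both. A representation is called dense if its image is dense. We prove the following three theorems.

\begin{thm}\label{thm open}
Let $\rank_K\G\ge 2$ and $k\ge 3$. There is a non-empty open set $\mathcal U\subseteq\Hom(F_k,G)$ such that every $\rho\in\mathcal U$ is dense, while the restriction of $\rho$ to every proper free factor of $F_k$ is injective and has discrete image.
\end{thm}

\begin{thm}\label{thm wandering}
The set $\mathcal U$ can be chosen so that only finitely many elements of $\Out(F_k)$ carry a member of $\mathcal U$ to a conjugate of a member of $\mathcal U$.
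\end{thm}

\begin{thm}\label{thm ergodic}
For every $k\ge 3$ the following are equivalent:
\begin{enumerate}
\item[(a)] $\Aut(F_k)$ acts ergodically on the set of dense representations $F_k\to G$;
\item[(b)] almost every dense representation $F_k\to G$ is redundant;
\item[(c)] $\rank_K\G=1$.
\end{enumerate}
\end{thm}

\begin{rem}
In the language of \cite{CV26}, Theorem \ref{thm open} shows that the Nielsen redundancy rank of $G$ is infinite whenever $\rank_K\G\ge2$. There is no restriction on $p$ or on the residue field. The theorems pass to central quotients of $G$, such as $\PSL_n(K)$, because a subgroup of $G$ is dense, or discrete, exactly when its image in such a quotient is.
\end{rem}

\begin{rem}
Our method is adapted from the work of Gelander and Meiri \cite{GM16} on maximal subgroups of $\SL_n(\Z)$. They enlarge a Schottky system by elements whose attracting points are placed in exact incidence with respect to a chosen group element. The ping-pong game does not see the incidence. Once the chosen element is available, however, the incidence produces commuting unipotents, and a theorem of Venkataramana \cite{Ve87} then yields the whole group. We plant two incidences between flags. They produce an element of finite order, and the part of Venkataramana's theorem is played by a theorem of Tits on open subgroups.

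Two further ideas come from Minsky \cite{Mi13}: the use of Whitehead's lemma to hide a bad word from all free factors, and the passage to dense representations by perturbation. The rank one case of Theorem \ref{thm ergodic} is Glasner's argument, combined with a theorem of Gelander and Minsky \cite{GMi13}.
\end{rem}

\section{Preliminaries}

We write $F=F_k$, where $k\ge 3$. The length of $w\in F$ is $\ell(w)$, and the length of its cyclic reduction is $\ell_c(w)$. A vector space over $K$ is given the maximum norm of some basis, and operators and functionals are given the operator norm. All these norms are ultrametric. The spectral radius of an operator $g$ is $r(g)$.

\subsection{Dense subgroups}

By restriction of scalars, $G$ is the group of $\Q_p$-points of a connected $\Q_p$-group, and Zariski-open subsets of $G^k$ are taken in this sense. A non-empty Zariski-open set is open, dense and of full measure. Since $G$ contains non-abelian free groups, the condition $\rho(w)\neq 1$ defines such a set for every $1\ne w\in F$. We fix a torsion-free compact open subgroup $C\le G$.

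\begin{thm}[Tits, see \cite{Pr82}]\label{thm tits}
Every proper open subgroup of $G$ is bounded.
\end{thm}

The theorem is proved in \cite{Pr82} for the subgroup generated by the unipotent elements, which equals $G$ by \cite[Theorem 7.6]{PR94}. The next lemma is a standard consequence.

\begin{lemma}[Density criterion]\label{lem density}
There is a non-empty Zariski-open set $\Omega\subseteq G^2$ with the following property. If $\Gamma\le G$ is unbounded and non-discrete, and $\Gamma\times\Gamma$ meets $\Omega$, then $\Gamma$ is dense.
\end{lemma}

\begin{proof}
The Lie algebra $\g$ of $G$ is simple over $\Q_p$. Let $\mathcal A\subseteq\End_{\Q_p}(\g)$ be the $\Q_p$-span of $\Ad(G)$, and let $\Omega$ be the set of pairs $(g_1,g_2)$ such that $\Ad g_1$ and $\Ad g_2$ generate the $\Q_p$-algebra $\mathcal A$. This set is Zariski-open. To see that it is non-empty, choose small $X,Y$ which generate $\g$ over $\Q_p$ (see \cite{Ku51}). The algebra generated by $\Ad\exp X$ and $\Ad\exp Y$ contains $\ad X$ and $\ad Y$. It therefore contains the image under $\Ad$ of an identity neighbourhood, and this image spans $\mathcal A$.

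The closure of $\Gamma$ is a $p$-adic Lie group. Its Lie algebra is non-zero and $\mathcal A$-invariant, so it equals $\g$. Thus the closure is open, and Theorem \ref{thm tits} applies.
\end{proof}

\subsection{Flags in rank two}

If $\rank_K\G\ge2$, there is a $K$-homomorphism $\iota:\mathbf L\to\G$ with finite kernel, where $\mathbf L$ is one of the split groups $\SL_3$ and $\Sp_4$ \cite[I.1.6.2]{Ma91}. Put $L=\mathbf L(K)\le\SL_d(K)$, with $d=3$ or $d=4$ accordingly.

We regard $\SL_2(K)$ as acting on $K^d$ by its irreducible representation in a monomial basis. This gives a homomorphism $\SL_2(K)\to L$, which we omit from the notation. When $d=4$ we scale the basis so that the invariant form is
$$
\omega(y,z)=y_1z_4-y_4z_1+y_2z_3-y_3z_2 .
$$
Set
$$
a(t)=\begin{pmatrix}t&0\\0&t^{-1}\end{pmatrix},\qquad
J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\qquad b(t)=a(t)J .
$$
Note that $b(t)^{-1}=b(-t)$.

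Let $B\le L$ be the upper triangular subgroup. A \emph{flag} is a point of $L/B$. The flags $gB$ and $g'B$ are \emph{opposite} if $g^{-1}g'$ lies in the big Bruhat cell $BJB$. This relation is symmetric. Let $\psi:\PP^1(K)\to L/B$ be the $\SL_2(K)$-equivariant map with $\psi(\infty)=B$. Then $\psi(0)=JB$, and distinct points are mapped to opposite flags.

\begin{defin}
A rational representation $W$ of $\mathbf L$ is \emph{proximal} if the highest weight $N$ of $a(t)$ on $W$ is positive and has multiplicity one.
\end{defin}

\begin{lemma}[Leading terms]\label{lem leading}
Let $W$ be proximal. Then $t^{-N}b(t)\in\End(W)$ is a polynomial in $t^{-1}$ whose constant term is a rank one operator $v\otimes\nu:z\mapsto\nu(z)v$. The function $\Delta_W(g):=\nu(gv)$ does not vanish on $BJB$.
\end{lemma}

\begin{proof}
The element $J$ interchanges the spaces of weights $i$ and $-i$. Hence the image of the constant term is the highest weight line, and its kernel is the sum of all weight spaces except the lowest. The diagonal torus of $L$ preserves the weight spaces and the positive root groups raise weights, so both subspaces are $B$-invariant. Finally, $\nu(Jv)\ne0$.
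\end{proof}

The representations $K^d$ and $\bigwedge^2K^d$ are proximal. We denote their highest weights by $N_1,N_2$ and their functions $\Delta_W$ by $\Delta_1,\Delta_2$. Up to a non-zero constant, $\Delta_j$ is the lower left $j\times j$ minor. Therefore
$$
BJB=\{g\in L\mid \Delta_1(g)\Delta_2(g)\ne0\}.
$$

The next lemma supplies the incidences. It has no analogue in rank one, where a flag which is not opposite to its image under $A$ is fixed by $A$.

\begin{lemma}[Incidences]\label{lem incidence}
Let $A=a(\alpha)$ with $|\alpha|>1$, and let $i\in\{1,2\}$. There is $\gamma\in L$ such that:
\begin{enumerate}
\item $\gamma B$ is opposite both to $B$ and to $JB$;
\item the function $g\mapsto\Delta_i(g^{-1}Ag)$ vanishes at $\gamma$, and its differential at $\gamma$ is non-zero;
\item $\Delta_{3-i}(\gamma^{-1}A\gamma)\ne0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We compute $\Delta_1$ and $\Delta_2$ up to non-zero constants.

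\smallskip\noindent\emph{The case $L=\SL_3(K)$.}
Write $A=\diag(\alpha_1,\alpha_2,\alpha_3)$; the $\alpha_j$ are distinct. Let $q$ be the first column of $g$ and let $\lambda$ be the last row of $g^{-1}$. The map $g\mapsto(q,\lambda)$ is an orbit map onto the set of pairs with $q\neq0$, $\lambda\neq0$ and $\lambda(q)=0$. In particular it is a submersion. We have
$$
\Delta_1(g^{-1}Ag)=\lambda(Aq),\qquad \Delta_2(g^{-1}Ag)=\lambda(A^{-1}q),
$$
and item 1 means that $q_1q_3\lambda_1\lambda_3\ne0$.

For $i=1$ take $q=(1,1,1)$ and $\lambda=(\alpha_2-\alpha_3,\ \alpha_3-\alpha_1,\ \alpha_1-\alpha_2)$. Then item 1 holds and $\lambda(q)=\lambda(Aq)=0$. The vectors $A^{-1}q,q,Aq$ are linearly independent. This gives item 3. It also shows that $\lambda\mapsto\lambda(Aq)$ is a non-zero linear function on the annihilator of $q$, which gives item 2. For $i=2$ replace $A$ by $A^{-1}$.

\smallskip\noindent\emph{The case $L=\Sp_4(K)$.}
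Write $A=\diag(\alpha_1,\alpha_2,\alpha_2^{-1},\alpha_1^{-1})$, with $\alpha_1=\alpha^3$ and $\alpha_2=\alpha$. Let $q,y$ be the first two columns of $g$. The map $g\mapsto(q,y)$ is an orbit map onto the set of linearly independent pairs with $\omega(q,y)=0$. We have
\begin{align*}
\Delta_1(g^{-1}Ag)&=\omega(q,Aq)=(\alpha_1^{-1}-\alpha_1)q_1q_4+(\alpha_2^{-1}-\alpha_2)q_2q_3,\\
\Delta_2(g^{-1}Ag)&=\omega(q,Aq)\,\omega(y,Ay)-\omega(q,Ay)\,\omega(y,Aq).
\end{align*}
Item 1 means that $q_1$, $q_4$, $q_1y_2-q_2y_1$ and $q_3y_4-q_4y_3$ are all non-zero.

For $i=1$ let $q$ be a zero of the non-degenerate quadratic form $\omega(q,Aq)$ with no vanishing coordinate. Then item 2 holds. The four linear functions
$$
\omega(q,Ay),\quad \omega(y,Aq),\quad q_1y_2-q_2y_1,\quad q_3y_4-q_4y_3
$$
of $y$ are not multiples of $\omega(q,y)$. So there is $y$ with $\omega(q,y)=0$ at which none of them vanishes. This gives items 1 and 3.

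For $i=2$ take $q=(1,0,1,1)$ and $y=(0,1,s,1)$. Then $\omega(q,y)=0$ and $\omega(q,Aq)\neq0$, and
$$
\alpha_1\alpha_2\,\Delta_2(g^{-1}Ag)=(1-\alpha_1^2)(1-\alpha_2^2)\,s-(1-\alpha_1\alpha_2)^2 .
$$
Let $s$ be the root of this linear function. Items 2 and 3 hold. Item 1 amounts to $s\ne1$, which is true because
$(1-\alpha_1\alpha_2)^2-(1-\alpha_1^2)(1-\alpha_2^2)=(\alpha_1-\alpha_2)^2\ne0$.
\end{proof}

\subsection{Schottky groups}

We collect some standard facts about Schottky subgroups of $\SL_2(K)$; see \cite{GP80,Se80}.

\begin{lemma}\label{lem schottky}
For every $m\ge2$ there is a subgroup $H\le\SL_2(K)$, free on $m$ generators, whose non-trivial elements are hyperbolic, and such that:
\begin{enumerate}
\item there are $\delta,c>0$ with $\|u\|\ge\delta e^{c\ell(u)}$ for every $u\in H$, and with $\|uu'\|\ge\delta\|u\|\|u'\|$ whenever $\ell(uu')=\ell(u)+\ell(u')$;
\item the stabiliser in $H$ of every point of $\PP^1(K)$ is cyclic;
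\item the limit set $\Lambda\subseteq\PP^1(K)$, that is, the closure of the set of fixed points of the non-trivial elements of $H$, is nowhere dense.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $m$ hyperbolic elements with $2m$ distinct fixed points. High powers of them play ping-pong with $2m$ disjoint discs which do not cover $\PP^1(K)$. The group $H$ that these powers generate is free. It acts freely on the Bruhat--Tits tree and cocompactly on its minimal subtree, which gives item 2. The orbit map is a quasi-isometric embedding of the Cayley tree of $H$, so it sends geodesics uniformly close to geodesics. Item 1 follows, since $\log\|u\|$ is proportional to the displacement of the base vertex.

If $\Lambda$ had an interior point, it would contain a neighbourhood of the repelling point of some $u\in H$. Applying powers of $u$, we would get $\Lambda=\PP^1(K)$. But $\Lambda$ lies in the union of the discs.
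\end{proof}

\subsection{Separable words}

An element of $F$ is \emph{separable} if it lies in a proper free factor. The \emph{Whitehead graph} of a cyclically reduced word has the generators and their inverses as vertices. It has an edge between $y^{-1}$ and $z$ for each pair $yz$ of cyclically consecutive letters.

\begin{thm}[Whitehead \cite{Wh36}, see \cite{St99}]\label{thm whitehead}
The Whitehead graph of a separable cyclically reduced word is disconnected or has a cut vertex.
\end{thm}

Fix a basis $h_1,\dots,h_m,x$ of $F$, where $m=k-1\ge2$, and put
$$
A:=h_1^2h_2^2\cdots h_m^2 .
$$

\begin{lemma}[Blocking]\label{lem blocking}
Let $w$ be a cyclically reduced word which, read cyclically, contains $x^{-1}A^jx$ or $xA^jx^{-1}$ for some $j\ne0$. Then $w$ is not separable.
\end{lemma}

\begin{proof}
After inverting $x$ or $w$ if necessary, we may assume that the subword is $x^{-1}A^jx$ with $j>0$. Suppose that $w$ is a shortest separable word which contains it. The subword contributes the cycle
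$$
x,\ h_1,\ h_1^{-1},\ h_2,\ h_2^{-1},\ \dots,\ h_m,\ h_m^{-1},\ x
$$
to the Whitehead graph. This cycle passes through every vertex other than $x^{-1}$. By Theorem \ref{thm whitehead}, the vertex $x^{-1}$ has only one neighbour $y$. So in the cyclic word $w$ every $x$ is followed by $y$ and every $x^{-1}$ is preceded by $y^{-1}$. Since $w$ is reduced and is not a power of $x$, we have $y\ne x^{\pm1}$.

The automorphism $x\mapsto xy^{-1}$, which fixes the $h_i$, deletes these occurrences of $y$ and $y^{-1}$. The resulting cyclic word is reduced, because $w$ does not contain $xyy^{-1}x^{-1}$. It is separable, it is shorter than $w$, and it still contains $x^{-1}A^jx$. This is a contradiction.
\end{proof}

\section{Proof of Theorems \ref{thm open} and \ref{thm wandering}}

In this section $\rank_K\G\ge2$. Both theorems follow from the next proposition.

\begin{prop}\label{prop main}
There are a rational representation $\tau:G\to\GL(V)$, a constant $c>0$ and an open set $\mathcal O\subseteq\Hom(F,G)$ such that:
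\begin{enumerate}
\item $r(\tau\rho(w))\ge e^{c\ell_c(w)}$ for every $\rho\in\mathcal O$ and every separable $w\in F$;
\item $\mathcal O$ contains a representation which is not injective.
\end{enumerate}
\end{prop}

Assume the proposition for the moment. Choose $\rho_0\in\mathcal O$ and $1\ne w_0\in\ker\rho_0$. Let $\mathcal O_0\subseteq\mathcal O$ be a relatively compact open neighbourhood of $\rho_0$ on which $\rho(w_0)\in C$, and put
$$
\mathcal U:=\{\rho\in\mathcal O_0\mid \rho(w_0)\ne1,\ (\rho(h_1),\rho(h_2))\in\Omega\}.
$$
This is an open dense subset of $\mathcal O_0$. Let $\rho\in\mathcal U$. The element $\rho(w_0)$ generates an infinite subgroup of $C$, and $\rho(h_1)$ generates an unbounded group by item 1. So $\rho$ is dense by Lemma \ref{lem density}. On the other hand, item 1 shows that no non-trivial element of a proper free factor is mapped into $C$. Hence $\rho$ is injective on this factor and its image is discrete. This proves Theorem \ref{thm open}.

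Since $\mathcal U$ is relatively compact, there is $c'$ such that $r(\tau\rho(w))\le e^{c'\ell_c(w)}$ for all $\rho\in\mathcal U$ and $w\in F$. Suppose that $\rho\in\mathcal U$, that $\varphi\in\Aut(F)$, and that $\rho\circ\varphi$ is conjugate to a member of $\mathcal U$. Then $c\,\ell_c(\varphi(w))\le c'\ell_c(w)$ for every primitive $w$. Only finitely many outer automorphisms satisfy such a bound \cite[\S3]{Mi13}. This proves Theorem \ref{thm wandering}.

\medskip

Here is the plan for Proposition \ref{prop main}. We send $h_1,\dots,h_m$ to the generators of a Schottky group $H$, and $x$ to a strongly contracting element of $L$ with attracting flag $f_+$ and repelling flag $f_-$. For ordinary ping-pong one would ask that the $H$-translates of $f_+$ and $f_-$ be pairwise opposite. We violate this on purpose: $Af_+$ will not be opposite to $f_+$, and $Af_-$ will not be opposite to $f_-$. A word can notice the violation only if it contains $x^{-1}A^jx$ or $xA^jx^{-1}$, so separable words never do. The word $x^{-1}AxA$ notices it twice. Its characteristic polynomial has two free coefficients, and each of the two incidences removes the leading term of one of them. A small correction then makes both coefficients vanish.

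\medskip

We turn to the details. Identify $\langle h_1,\dots,h_m\rangle$ with a group $H\le\SL_2(K)$ as in Lemma \ref{lem schottky}. After conjugating $H$ we may assume that $A=a(\alpha)$ with $|\alpha|>1$. Since $A$ is not a proper power in $H$, the stabiliser of $\infty$ in $H$ is $\langle A\rangle$.

Signs $\e,\e'$ range over $\{\pm1\}$. Call a triple $(\e,u,\e')$ with $u\in H$ \emph{admissible} if $\e\ne\e'$ or $u\notin\langle A\rangle$.

\begin{claim}\label{claim flags}
There are $g_+,g_-\in L$ such that:
\begin{enumerate}
\item $g_+$ satisfies items 2 and 3 of Lemma \ref{lem incidence} for $i=1$, and $g_-$ satisfies them for $i=2$;
\item the flags $g_+B$ and $g_-B$ are opposite to $\psi(\xi)$ for every $\xi\in\Lambda$;
\item $g_\e^{-1}ug_{\e'}\in BJB$ for every admissible $(\e,u,\e')$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $\gamma_+$ and $\gamma_-$ be given by Lemma \ref{lem incidence} for $i=1$ and $i=2$ respectively. We look for $g_\e=a(s_\e)\gamma_\e$ with $(s_+,s_-)\in(K^\times)^2$. Since $a(s_\e)$ commutes with $A$, item 1 holds for every choice.

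Let $\Sigma_\e$ be the set of $\xi\in\PP^1(K)$ such that $\psi(\xi)$ is not opposite to $\gamma_\e B$. This set is Zariski-closed and contains neither $0$ nor $\infty$, so it is a finite subset of $K^\times$. Item 2 says that $s_\e^2\Sigma_\e\cap\Lambda=\emptyset$. The squaring map on $K^\times$ is open, and $\Lambda$ is closed and nowhere dense. Hence item 2 holds on an open dense set of parameters.

Now fix an admissible triple and $j\in\{1,2\}$. We show that the Laurent polynomial $\Delta_j(g_\e^{-1}ug_{\e'})$ in $s_+,s_-$ is non-zero. We have
$$
g_\e^{-1}ug_{\e'}=\gamma_\e^{-1}J\;b(-s_\e)\;u\;b(s_{\e'})\;J^{-1}\gamma_{\e'} .
$$
By Lemma \ref{lem leading}, the coefficient of $(s_\e s_{\e'})^{N_j}$ is
$$
\pm\,\Delta_j(\gamma_\e^{-1}J)\,\Delta_j(u)\,\Delta_j(J^{-1}\gamma_{\e'}).
$$
The outer factors are non-zero because $\gamma_\pm B$ are opposite to $JB$. If $u\notin\langle A\rangle$ then $u\infty\ne\infty$, so the middle factor is non-zero as well.

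In the remaining case $u=A^l$ and $\e\ne\e'$. Then $g_\e^{-1}ug_{\e'}=\gamma_\e^{-1}b(s)J^{-1}\gamma_{\e'}$, where $s=\alpha^ls_{\e'}/s_\e$. The coefficient of $s^{N_j}$ is $\Delta_j(\gamma_\e^{-1})\Delta_j(J^{-1}\gamma_{\e'})$, which is again non-zero.

Thus item 3 is the conjunction of countably many open dense conditions, and Baire's theorem completes the proof.
\end{proof}

Next we choose $V$. Take a faithful representation $V_0$ of $\G$, let $n_0$ be the dimension of the highest weight space of $\iota(a(t))$ in $V_0$, and let $\tau$ be the action on $V:=\bigwedge^{n_0}V_0$. Through $\iota$, this is a proximal representation of $\mathbf L$. Let $N,v,\nu$ be as in Lemma \ref{lem leading}, and put
$$
v_\e:=g_\e v,\qquad \nu_\e:=\nu\circ g_\e^{-1}.
$$
For $u\in\SL_2(K)$ let $\|u\|_V$ be the norm of $u$ as an operator on $V$. By the Cartan decomposition, $\|u\|_V/\|u\|^N$ is bounded above and below by positive constants. So Lemma \ref{lem schottky} gives $0<\delta\le1$ and $c>0$ such that, for $u,u'\in H$ with $\ell(uu')=\ell(u)+\ell(u')$,
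\begin{equation}\label{eq norms}
\|u\|_V\ge\delta e^{c\ell(u)},\qquad \|uu'\|_V\ge\delta\|u\|_V\|u'\|_V .
\end{equation}

\begin{claim}\label{claim uniform}
There is $c_1>0$ such that $|\nu_\e(uv_{\e'})|\ge c_1\|u\|_V$ for every admissible $(\e,u,\e')$.
\end{claim}

\begin{proof}
Each number $\nu_\e(uv_{\e'})=\Delta_V(g_\e^{-1}ug_{\e'})$ is non-zero, by Claim \ref{claim flags} and Lemma \ref{lem leading}. If the claim fails, there are therefore signs $\e,\e'$ and distinct elements $u_n\in H$ with $|\nu_\e(u_nv_{\e'})|/\|u_n\|_V\to0$.

Write $u_n=\sigma_nb(t_n)(\sigma_n')^{-1}$, where $\sigma_n,\sigma_n'\in\SL_2(K)$ have integral entries and $|t_n|=\|u_n\|\to\infty$. We may assume that $\sigma_n\to\sigma$ and $\sigma'_n\to\sigma'$. For $\xi\ne\sigma'\infty$ we have $u_n\xi\to\sigma\infty$. Taking $\xi\in\Lambda$ shows that $\sigma\infty\in\Lambda$. The same argument for $u_n^{-1}$ shows that $\sigma'\infty\in\Lambda$. By Lemma \ref{lem leading} and item 2 of Claim \ref{claim flags},
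$$
t_n^{-N}\nu_\e(u_nv_{\e'})\longrightarrow\Delta_V(g_\e^{-1}\sigma)\,\Delta_V((\sigma')^{-1}g_{\e'})\ne0 .
$$
Since $\|u_n\|_V$ is comparable to $|t_n|^N$, this is a contradiction.
\end{proof}

Fix $M\ge1$ which bounds the norms of $v_\pm$ and $\nu_\pm$. Then fix $\kappa$ and $\eta$ with
$$
0<\kappa<\min\{\|v_+\|,\ \|v_-\|,\ c_1/M\},\qquad
0<\eta<\min\{1,\ c_1/M^2,\ \kappa c_1/M\}.
$$
For $t\in K^\times$ let $\mathcal O_t$ be the open set of all $\rho\in\Hom(F,G)$ such that:
\begin{enumerate}
\item[(i)] $\|\tau\rho(y)-y\|<\eta\delta^2\|y\|_V$ for $y\in\{h_1^{\pm1},\dots,h_m^{\pm1}\}$;
\item[(ii)] $\|(\e t)^{-N}\tau\rho(x^\e)-v_\e\otimes\nu_{-\e}\|<\eta$ for $\e=\pm1$.
\end{enumerate}
In (i), and below, an element of $H$ also stands for the operator by which it acts on $V$.

\begin{claim}\label{claim pingpong}
Suppose that $c_1\delta|t|^N\ge e^c$. Then $r(\tau\rho(w))\ge e^{c\ell_c(w)}$ for every $\rho\in\mathcal O_t$ and every separable $w$.
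\end{claim}

\begin{proof}
We first show that for all $u\in H$
\begin{equation}\label{eq stable}
\|\tau\rho(u)-u\|\le\eta\|u\|_V,\qquad\text{and hence}\qquad \|\tau\rho(u)\|=\|u\|_V .
\end{equation}
We use induction on the length of the reduced word $u=y_1\cdots y_l$. We have
$$
\tau\rho(u)-u=\sum_{i=1}^l\tau\rho(y_1\cdots y_{i-1})\,\bigl(\tau\rho(y_i)-y_i\bigr)\,y_{i+1}\cdots y_l .
$$
By the induction hypothesis, (i) and \eqref{eq norms}, the norm of the $i$-th term is at most
$$
\eta\delta^2\,\|y_1\cdots y_{i-1}\|_V\,\|y_i\|_V\,\|y_{i+1}\cdots y_l\|_V\le\eta\|u\|_V .
$$
The ultrametric inequality gives \eqref{eq stable}. Applying \eqref{eq norms} and \eqref{eq stable} to powers, we obtain the claim for all $w$ which are conjugate into $H$.

Let $D_\e$ be the closed ball of radius $\kappa$ around $v_\e$. All its elements have norm $\|v_\e\|$. Suppose that $(-\e,u,\e')$ is admissible and $z\in D_{\e'}$. We assert that
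\begin{equation}\label{eq step}
\tau\rho(x^\e u)z\in\mu D_\e\quad\text{for some $\mu\in K$ with }|\mu|\ge c_1|t|^N\|u\|_V .
\end{equation}
Put $z'=\tau\rho(u)z$, so that $\|z'\|\le M\|u\|_V$. Then
$$
\nu_{-\e}(z')=\nu_{-\e}(uv_{\e'})+\nu_{-\e}\bigl(u(z-v_{\e'})\bigr)+\nu_{-\e}\bigl((\tau\rho(u)-u)z\bigr).
$$
The first term has absolute value at least $c_1\|u\|_V$ by Claim \ref{claim uniform}. The other two are bounded by $M\kappa\|u\|_V$ and $M^2\eta\|u\|_V$, which are strictly smaller. Thus $|\nu_{-\e}(z')|\ge c_1\|u\|_V$. By (ii),
$$
\tau\rho(x^\e)z'=(\e t)^N\bigl(\nu_{-\e}(z')v_\e+z''\bigr),\qquad
\|z''\|\le\eta M\|u\|_V\le\kappa|\nu_{-\e}(z')| .
$$
This proves \eqref{eq step}.

Finally, let $w$ be separable and not conjugate into $H$. After conjugation,
$$
w=x^{\e_1}u_1x^{\e_2}u_2\cdots x^{\e_l}u_l
$$
is cyclically reduced, where $l\ge1$ and the $u_i\in H$ may be trivial. Read the indices modulo $l$. If $\e_{i+1}=-\e_i$, then $u_i\ne1$ because the word is cyclically reduced, and $u_i$ is not a non-trivial power of $A$ by Lemma \ref{lem blocking}. So every triple $(-\e_i,u_i,\e_{i+1})$ is admissible. Applying \eqref{eq step} repeatedly, we get for all $n\ge1$
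$$
\|\tau\rho(w)^nv_{\e_1}\|\ge\|v_{\e_1}\|\Bigl(\prod_{i=1}^lc_1|t|^N\|u_i\|_V\Bigr)^n .
$$
By \eqref{eq norms} and the assumption on $t$, the $i$-th factor is at least $e^{c(1+\ell(u_i))}$. The claim follows.
\end{proof}

\begin{claim}\label{claim relation}
If $|t|$ is large enough, then $\mathcal O_t$ contains a representation $\rho_0$ with $\rho_0\bigl((x^{-1}AxA)^{24}\bigr)=1$.
\end{claim}

\begin{proof}
For $(p_+,p_-)\in L^2$ and $t\in K^\times$ put
$$
X=p_+b(t)p_-^{-1},\qquad A_\pm=p_\pm^{-1}Ap_\pm .
$$
The matrix $X^{-1}AXA$ is conjugate to $b(-t)A_+b(t)A_-$. Put $s=t^{-1}$, and for $j=1,2$ let
$$
P_j(p_+,p_-,s):=(-1)^{N_j}s^{2N_j}\tr{\textstyle\bigwedge^j}(X^{-1}AXA).
$$
By Lemma \ref{lem leading}, $P_j$ extends to a polynomial function on $L^2\times K$, and
$$
P_j(p_+,p_-,0)=\Delta_j(A_+)\,\Delta_j(A_-).
$$

Consider the point $(g_+,g_-,0)$. By item 1 of Claim \ref{claim flags}, at this point $\Delta_1(A_+)=\Delta_2(A_-)=0$, while $\Delta_1(A_-)$ and $\Delta_2(A_+)$ are non-zero. So $P_1$ and $P_2$ vanish there, and their differentials in the directions of $L^2$ are
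$$
\Delta_1(A_-)\,d\bigl(\Delta_1(A_+)\bigr)\qquad\text{and}\qquad \Delta_2(A_+)\,d\bigl(\Delta_2(A_-)\bigr).
$$
Both are non-zero, and they involve different factors of $L^2$. Hence they are linearly independent. By the implicit function theorem over $K$, for all large $|t|$ there are $p_\pm(t)\in L$ such that
$$
P_1(p_+(t),p_-(t),t^{-1})=P_2(p_+(t),p_-(t),t^{-1})=0,
$$
and $p_\pm(t)\to g_\pm$ as $|t|\to\infty$.

For the corresponding matrix $X=X(t)$, the characteristic polynomial of $X^{-1}AXA$ is $T^3-1$ if $L=\SL_3(K)$. If $L=\Sp_4(K)$ it is reciprocal, so it equals $T^4+1$. In both cases $(X^{-1}AXA)^{24}=1$.

Define $\rho_0$ by $\rho_0(h_i)=\iota(h_i)$ and $\rho_0(x)=\iota(X(t))$. Condition (i) is trivially satisfied. Moreover $X(t)^\e=p_\e(t)\,b(\e t)\,p_{-\e}(t)^{-1}$, so Lemma \ref{lem leading} gives
$$
(\e t)^{-N}\tau\rho_0(x^\e)\longrightarrow v_\e\otimes\nu_{-\e}\qquad\text{as }|t|\to\infty .
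$$
Thus (ii) holds when $|t|$ is large.
\end{proof}

The word $(x^{-1}AxA)^{24}$ is non-trivial in $F$. By Claims \ref{claim pingpong} and \ref{claim relation}, the set $\mathcal O=\mathcal O_t$ has both properties required in Proposition \ref{prop main} once $|t|$ is large enough. \qed

\section{Proof of Theorem \ref{thm ergodic}}

Let $\mathcal R$ be the set of redundant representations. It is $\Aut(F)$-invariant and consists of dense representations.

Suppose first that $\rank_K\G\ge2$. We show that (a) and (b) both fail. The elements of $G$ with spectral radius greater than $1$ in a fixed faithful representation form a non-empty open set $Y$. By Lemma \ref{lem density}, every pair in the non-empty open set $\Omega\cap\bigl((C\setminus\{1\})\times Y\bigr)$ generates a dense subgroup. Since $k\ge3$, it follows that $\mathcal R$ has positive measure. The set $\mathcal U$ of Theorem \ref{thm open} also has positive measure. It consists of dense representations and is disjoint from $\mathcal R$.

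In rank one we use the following two results.

\begin{thm}[Weidmann \cite{We02}, see \cite{Gl09}]\label{thm weidmann}
Suppose that $F$ acts without inversions on a simplicial tree, and that the action is not free. Then some primitive element of $F$ fixes a vertex.
\end{thm}

\begin{thm}[Gelander--Minsky \cite{GMi13}]\label{thm GM}
For $k\ge3$ the action of $\Aut(F_k)$ on $\mathcal R$ is ergodic.
\end{thm}

Suppose that $\rank_K\G=1$. By Theorem \ref{thm GM} it is enough to prove (b). The group $G$ acts without inversions on its Bruhat--Tits tree, with compact open vertex stabilisers. Since $F$ is countable and $\Aut(F)$ preserves the measure, almost every $\rho$ is injective and satisfies $(\rho(y_1),\rho(y_2))\in\Omega$ for every basis $y_1,\dots,y_k$ of $F$. Let $\rho$ be a dense representation with these two properties.

The group $\rho(F)$ meets a vertex stabiliser non-trivially. By Theorem \ref{thm weidmann} there is a basis $y_1,\dots,y_k$ in which $\rho(y_1)$ is elliptic. Since $\rho(F)$ is unbounded, one of the elements $\rho(y_j)$ or $\rho(y_iy_j)$, $i<j$, is hyperbolic \cite[I.6.5]{Se80}. In either case $j\neq 1$. After replacing $y_j$ by $y_iy_j$ if necessary and reordering, we may assume that $\rho(y_2)$ is hyperbolic.

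The group $\rho(\langle y_1,y_2\rangle)$ is then unbounded. It is non-discrete because $\rho(y_1)$ is elliptic of infinite order. By Lemma \ref{lem density} it is dense. As $k\ge3$, the representation $\rho$ is redundant. \qed

\section{Questions}

\begin{que}
Let $\rank_K\G\ge2$. Is almost every dense representation either redundant, or contained in an open set with the finiteness property of Theorem \ref{thm wandering}?
\end{que}

\begin{que}
Does Theorem \ref{thm ergodic} hold over local fields of positive characteristic? We used characteristic zero both for the homomorphism $\SL_2\to\mathbf L$ and for the density criterion.
\end{que}

\begin{que}
Let $\rank_K\G=1$. Is \emph{every} dense representation $F_k\to G$ redundant once $k$ is large enough? The argument of the previous section discards the representations with torsion in their image. See \cite{GL26} for a study of $\PSL_2(\Q_p)$.
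\end{que}

\begin{que}
Can a representation which satisfies item 1 of Proposition \ref{prop main} map $F_k$ onto a lattice of a $p$-adic group of higher rank?
\end{que}

\end{document}
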